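\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\hat}{\widehat}

\title{Sharp Self-regularization of the Unconstrained\\ Gaussian NPMLE in Every Dimension}
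\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Polyanskiy and Wu \cite{PW20} proved that the nonparametric maximum likelihood estimator (NPMLE) of a Gaussian location mixture on the line has $O(\log n)$ atoms with high probability when the mixing distribution is subgaussian. They conjectured a polylogarithmic bound in higher dimensions. Such bounds have since been proved when the likelihood is maximized over a fixed compact set of means.

We prove the conjecture for the unconstrained estimator, with the optimal exponent: in dimension $d$ it has $O((\log n)^d)$ atoms. The same estimator has $O((\log n/\log\log n)^d)$ atoms when the mixing distribution has compact support, which is also optimal. It has $\Theta((\log n)^{d/2})$ atoms when the data come from a finite mixture. In particular, a standard normal sample on the line is fitted with $\Theta(\sqrt{\log n})$ components. The proof bounds the number of atoms through the Hessian of the maximal likelihood with respect to the observations.
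\end{abstract}

\tableofcontents

\section{Introduction}

Let $\varphi$ be the standard normal density on $\R^d$, and write $p_\gamma=\gamma*\varphi$ for a measure $\gamma$. We observe independent $X_1,\dots,X_n$ with density $p_\pi$, where the mixing distribution $\pi$ is unknown. The \emph{nonparametric maximum likelihood estimator} (NPMLE) of Kiefer and Wolfowitz \cite{KW56} is
\begin{equation}\label{eq:npmle}
\hat\pi\in\arg\max_{\gamma}\sum_{i=1}^n\log p_\gamma(X_i),
\end{equation}
where $\gamma$ ranges over all probability measures on $\R^d$. It uses no tuning parameter and no information about $\pi$. We study the size $\hat k=|\supp(\hat\pi)|$ of the model that it selects.

Convex geometry gives a solution with at most $n$ atoms \cite{Lin83}. For $d=1$, Polyanskiy and Wu \cite[Theorem 1]{PW20} proved the deterministic bound $\hat k\lesssim 1+(\max_iX_i-\min_iX_i)^2$. For subgaussian $\pi$ this is $O(\log n)$ with high probability, a phenomenon they named \emph{self-regularization}. They conjectured \cite[Section 5.6]{PW20} that for $d\ge2$ the solution is unique and typically has $(\log n)^{C(d)}$ atoms.

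The deterministic theory does not extend to $d\ge2$. Uniqueness can fail \cite{SGS25}, and bounded data sets can force arbitrarily many atoms \cite{PS25}. Wang \cite{Wan26} showed that uniqueness does hold almost surely. Sparsity is known for two modifications of \eqref{eq:npmle}. Han, Shen and Wu \cite{HSW26} restrict $\gamma$ to a fixed cube containing $\supp(\pi)$. They obtain $O_P((\log n/\log\log n)^d)$ atoms, and $O_P(1)$ atoms if $\pi$ is finitely supported. Jiang \cite{Jia26} restricts $\gamma$ to a fixed compact set, randomly reweights the likelihood, and obtains $O((\log n/\log\log n)^d+\log n)$ atoms. For \eqref{eq:npmle} itself with $d\geq2$, we know of no earlier bound better than $n$. Our first result gives the correct order.

\begin{theorem}[Gaussian mixtures in dimension $d$]\label{thm:main}
Let $d\ge1$, $A>0$ and $n\ge2$. If $\pi$ is supported in a ball of radius $a$, then with probability at least $1-n^{-A}$,
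\begin{equation}\label{eq:main}
\hat k\le C(d,A)\,(a^2+\log n)^d .
\end{equation}
If $\pi$ is $s$-subgaussian, meaning that $\int e^{y\cdot\theta}\pi(d\theta)\le e^{s|y|^2/2}$ for all $y\in\R^d$, then with probability at least $1-n^{-A}$,
\begin{equation}\label{eq:main2}
\hat k\le C(d,A,s)\,(\log n)^d .
\end{equation}
For $\pi=N(0,sI)$ with $s>0$, we have $\hat k\ge c(d,s)(\log n)^d$ with probability tending to one.
\end{theorem}

For simpler $\pi$, the same estimator selects a smaller model. The next result improves on \cite{PW20} already for $d=1$.

\begin{theorem}[Adaptation]\label{thm:adapt}
Fix $d\ge1$ and $b>0$. There are constants $c,C>0$, depending only on $d$ and $b$, such that the following hold with probability tending to one, uniformly over $\pi$ supported in a ball of radius $b$.
\begin{enumerate}
\item[(a)] $\hat k\le C(\log n/\log\log n)^d$.
\item[(b)] If $\pi$ has at most $\sqrt{\log n}$ atoms, then $c(\log n)^{d/2}\le\hat k\le C(\log n)^{d/2}$.
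\end{enumerate}
The order in (a) is attained by each such $\pi$ that has a density bounded away from zero on some cube.
\end{theorem}

\begin{remark}[The support constraint]
Part (a) shows that the worst-case model size in \cite{HSW26} is reached without knowing a set that contains $\supp(\pi)$. For $d=1$, this possibility is raised in a footnote of \cite[Section 5.3]{PW20}, whose authors declined to conjecture it.
\end{remark}

\begin{remark}[Finite mixtures]
It is asked in \cite[Section 5.6]{PW20} whether $O(\log n)$ is tight for an $N(0,1)$ sample. By part (b) it is not, and the correct order is $\sqrt{\log n}$. In particular $\hat k$ diverges, so the $O_P(1)$ bound of \cite{HSW26} needs the support constraint.
\end{remark}

\begin{remark}[Density estimation]
In each of the three cases, Proposition~\ref{prop:stat} bounds $nH^2(p_{\hat\pi},p_\pi)$ by the same quantity as $\hat k$, where $H$ is the Hellinger distance. For subgaussian $\pi$, this rate is due to Hundrieser and Manole \cite{HM26} for $d=1$ and to Wang and Li \cite{WL26} in general. We give a separate proof because we also need to control derivatives.
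\end{remark}

The proofs in \cite{PW20,HSW26} count critical points of the function in the first-order optimality condition. We work instead with the space $F$ spanned by $e^{\theta\cdot x}$, $\theta\in\supp(\hat\pi)$. It has dimension $\hat k$ and is closed under differentiation. The Hessian of the maximal log-likelihood, as a function of the sample, dominates a Dirichlet form on $F$. A change of variables in the sample space shows that this form has few large eigenvalues. A chaining argument then bounds all derivatives on a subspace of $F$ of small codimension. Functions in this subspace are close to polynomials of low degree, which limits its dimension.

The change of variables follows an idea of Jiang \cite{Jia26}, who applies it to artificial random weights. Here we move the observations themselves. Measuring model size by sensitivity to the data is also familiar from Stein's degrees-of-freedom formula; see \cite{MW00}.

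Section~\ref{sec:opt} derives the optimality conditions. Section~\ref{sec:count} proves the upper bounds, using statistical estimates established in Section~\ref{sec:stat}. Section~\ref{sec:lower} proves the lower bounds, and Section~\ref{sec:discuss} lists open problems.

We write $B_r$ for the closed ball of radius $r$ about the origin, $\avg_Q$ for the Lebesgue average over $Q$, and $\cF$ for the Fourier transform. The letters $\alpha,\beta$ denote multi-indices. The unnormalized empirical process is $\G h=\sum_ih(X_i)-n\int hp_\pi$.

\section{Optimality conditions}\label{sec:opt}

\subsection{First and second order}

Let $g_\gamma(x)=p_\gamma(x)/\varphi(x)=\int e^{\theta\cdot x-|\theta|^2/2}\gamma(d\theta)$, a log-convex function. We write $p,g$ when $\gamma=\pi$, and $\hat p,\hat g$ when $\gamma=\hat\pi$.

We use three known facts. The NPMLE is supported in the convex hull of the sample \cite{SGS25}. For Lebesgue-almost every sample it is unique and has at most $n$ atoms \cite{Wan26}; we consider only such samples. Finally \cite{Lin83},
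\begin{equation}\label{eq:kkt}
\frac1n\sum_{i=1}^n\frac{\varphi(X_i-\theta)}{\hat p(X_i)}\le1\quad\text{for all }\theta\in\R^d,\quad\text{with equality on }\supp(\hat\pi).
\end{equation}

For $f\in F=\mathrm{span}\{e^{\theta\cdot x}:\theta\in\supp(\hat\pi)\}$, put $\bar f=f/\hat g$. The equalities in \eqref{eq:kkt} say that
\begin{equation}\label{eq:quad}
\int f\varphi=\frac1n\sum_i\bar f(X_i),\qquad f\in F.
\end{equation}
For small $|\epsilon|$, we have $\hat g+\epsilon f=g_\mu$ for a positive measure $\mu$ of mass $1+\epsilon\int f\varphi$. If $f$ vanishes on the sample, then $\mu$ is also an NPMLE, so $f=0$. Hence
\[
\|f\|^2=\frac1n\sum_i\bar f(X_i)^2
\]
defines a Euclidean norm on $F$. Choose an orthonormal basis $(f_j)$, and let $\Gamma$ be the $nd\times\hat k$ matrix with columns $n^{-1/2}(\nabla\bar f_j(X_i))_{i\le n}$.

The function $\Psi(x)=\max_\gamma\sum_i\log g_\gamma(x_i)$ is finite and convex on $\R^{nd}$. By Alexandrov's theorem, it almost surely has a second-order expansion at the sample $X$.

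\begin{lemma}\label{lem:hess}
With $\hat g$ held fixed, the function $\Psi_0(x)=\Psi(x)-\sum_i\log\hat g(x_i)$ almost surely satisfies $\nabla\Psi_0(X)=0$ and $\nabla^2\Psi_0(X)\succeq\Gamma\Gamma^\top$.
\end{lemma}

\begin{proof}
The first claim holds because $\Psi_0\ge0=\Psi_0(X)$. Normalize the measure $\mu$ above and use it as a competitor at $X+\epsilon y$. By \eqref{eq:quad} and $\log(1+z)\le z$,
\begin{align*}
\Psi_0(X+\epsilon y)&\ge\sum_i\big[\log(1+\epsilon\bar f(X_i+\epsilon y_i))-\epsilon\bar f(X_i)\big]\\
&=\epsilon^2\sum_i\big[y_i\cdot\nabla\bar f(X_i)-\tfrac12\bar f(X_i)^2\big]+o(\epsilon^2).
\end{align*}
For $f=n^{-1/2}\sum_jc_jf_j$, the last sum equals $y^\top\Gamma c-|c|^2/2$. Take $c=\Gamma^\top y$.
\end{proof}

\subsection{Two regimes}

By translation equivariance, we may center all balls at the origin. We treat a general regime and a bounded regime together.
\begin{itemize}
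\item[(G)] $\pi(B_a)=1$ and $\tau=R=\lceil\sqrt{a^2+\log n}\,\rceil$.
\item[(B)] $\pi(B_b)=1$ and $R=\sqrt{\log n}$. Either $\tau=\lceil\sqrt{\log n/\log\log n}\,\rceil$, or $\pi$ has at most $R$ atoms and $\tau=\lceil\sqrt R\,\rceil$. In both cases $\sqrt R\le\tau=o(R)$.
\end{itemize}
Set
\[
K=\tau^{2d},\qquad D=\max(d,2),\qquad L=K^{1/D},\qquad t=L/K,\qquad\rho(x)=\sqrt{\tau^2+|x|^2}.
\]
Our goal is $\hat k\le CK$. Note that $t\le K^{-1/2}\to0$. Constants may depend on $d$ and $A$, and in regime (B) on $b$. Since $\hat k\le n$, we may assume that $n$ is large. \emph{With high probability} means with probability at least $1-C(n^{-A}+e^{-AL})$.

With high probability all $X_i$ lie in $B_{C_0R}$, for a suitable $C_0\geq 1$, and at least half of them lie in $B_{2\tau}$. We work on this event. By \eqref{eq:kkt} at $\theta=0$, some $X_i\in B_{2\tau}$ has $\hat g(X_i)\ge1/2$. The integrand defining $\hat g(X_i)$ is at most $e^{2\tau^2}$, and at most $e^{-5\tau^2/2}$ for $\theta\notin B_{5\tau}$. Therefore both $p$ and $\hat p$ belong to the convex class
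\[
\cQ=\{p_\gamma:\ \gamma\text{ is a probability measure on }B_{C_0R},\ \gamma(B_{5\tau})\ge e^{-3\tau^2}\}.
\]
Every $p_\gamma\in\cQ$ satisfies
\begin{equation}\label{eq:reg}
g_\gamma\ge e^{-C\tau\rho},\qquad|\partial^\beta\log p_\gamma|\le C_\beta\rho^{|\beta|}\quad(\beta\ne0).
\end{equation}
The first bound is immediate. It implies that the posterior mean of $e^{|\theta-x|^2/2}$, which equals $\varphi(0)/p_\gamma(x)$, is at most $e^{C\rho^2}$. So the posterior mean of $|\theta-x|^j$ is at most $C_j\rho^j$. This gives $|\partial^\beta p_\gamma|\le C_\beta\rho^{|\beta|}p_\gamma$, and hence the second bound. In regime (B), the derivatives of $\log g$ are cumulants of a bounded vector, so
\begin{equation}\label{eq:regB}
|\nabla\log g|\le b,\qquad|\partial^\beta\log g|\le C_\beta\quad(\beta\ne0).
\end{equation}

\section{Counting the atoms}\label{sec:count}

Let $\psi=\rho^4/4$, so that $\rho^2I\preceq\nabla^2\psi\preceq3\rho^2I$. Define
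\[
\cA h=p^{-1}\dv\big(p\,(\nabla^2\psi)^{-1}\nabla h\big).
\]
The following statistical input is proved in Section~\ref{sec:stat}.

\begin{proposition}\label{prop:stat}
Let $\ell=\log(\hat p/p)$. In both regimes, with high probability:
\begin{enumerate}
\item[(i)] $n\int(\hat p-p)^2/(\hat p+p)\le CK$;
\item[(ii)] $|\sum_i\cA\ell(X_i)|\le CK$;
\item[(iii)] $\sum_i\big(\rho^{-2}|\nabla\ell|^2+\rho^{-4}|\nabla^2\ell|^2\big)(X_i)\le CK^{3/2}$;
\item[(iv)] for each $\delta>0$, at most $C_\delta K$ indices satisfy $|\nabla\ell(X_i)|>\delta\rho(X_i)$.
\end{enumerate}
\end{proposition}

We also need two lemmas, proved at the end of this section. Let $S$ be the positive semidefinite operator on $F$ defined by
\[
\langle f,Sf\rangle=\frac1n\sum_i\frac{|\nabla\bar f(X_i)|^2}{\rho(X_i)^2}.
\]

\begin{lemma}\label{lem:det}
With high probability, $\log\det(I+tS)\le CL$.
\end{lemma}

\begin{lemma}\label{lem:chain}
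Let $M_1,\dots,M_d$ be commuting operators on a finite-dimensional Euclidean space. Suppose that $\omega,\Lambda\ge1$ and $W\succeq0$ satisfy
\[
M_l^*M_l\preceq\omega^2(I+W)\quad(l\le d),\qquad\log\det(I+\Lambda^{1-D}W)\le\Lambda .
\]
Then there is a subspace of codimension at most $C\Lambda^D$ on which
\begin{equation}\label{eq:chain}
\|M^\alpha f\|\le e^{C_\eta\omega^2}\eta^{|\alpha|}\sqrt{\alpha!}\,\|f\|\qquad\text{for all }\alpha\text{ and all }\eta\in(0,\tfrac12].
\end{equation}
Here $C$ depends only on $d$, and $C_\eta$ only on $d$ and $\eta$.
\end{lemma}

We apply Lemma~\ref{lem:chain} to $M_l=\partial_l$ on $F$, using the identity
\begin{equation}\label{eq:leib}
\overline{\partial_lf}=\partial_l\bar f+\bar f\,\partial_l\log\hat g .
\end{equation}
To interpret its conclusion, expand $f=\sum_\alpha c_\alpha h_\alpha$ in the orthonormal Hermite basis of $L^2(\varphi)$. Then $\sqrt{\alpha!}\,c_\alpha=\int(\partial^\alpha f)\varphi$, which is at most $\|\partial^\alpha f\|$ in absolute value by \eqref{eq:quad}. Mehler's formula gives $\sum_\alpha\eta^{|\alpha|}h_\alpha(x)^2=(1-\eta^2)^{-d/2}e^{\eta|x|^2/(1+\eta)}$. Thus, if $\|f\|=1$ and \eqref{eq:chain} holds,
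\begin{equation}\label{eq:herm}
|c_\alpha|\le e^{C_\eta\omega^2}\eta^{|\alpha|},\qquad f(x)^2\le Ce^{\eta|x|^2}\sum_\alpha\eta^{-|\alpha|}c_\alpha^2 .
\end{equation}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
For $d=1$, \eqref{eq:main} follows from \cite[Theorem 1]{PW20}. Let $d\ge2$ and work in regime (G). Then $L=\tau^2\ge\log n$, so all failure probabilities are $O(n^{-A})$. The implied constant is removed by increasing $A$.

At the sample points, $\rho$ and $|\nabla\log\hat g|$ are at most $C\tau$. So \eqref{eq:leib} gives $M_l^*M_l\preceq C\tau^2(I+S)$. Since $t=L^{1-D}$, Lemma~\ref{lem:det} allows us to apply Lemma~\ref{lem:chain} with $W=S$, $\omega=C\tau$ and $\Lambda=CL$. We get a subspace $F_0\subset F$ of codimension at most $CK$.

Suppose that $f\in F_0$ has $\|f\|=1$ and $c_\alpha=0$ for all $|\alpha|\le N$. By \eqref{eq:reg} and \eqref{eq:herm} with $\eta=1/2$,
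\[
1\le\max_i\bar f(X_i)^2\le e^{C\tau^2}\sum_{|\alpha|>N}2^{-|\alpha|}.
\]
This is false when $N$ is a large constant multiple of $\tau^2$. Hence $\dim F_0\le(N+1)^d\le CK$, which proves \eqref{eq:main}.

For subgaussian $\pi$, choose $a=C\sqrt{\log n}$ with $\pi(B_a^c)\le n^{-A-2}$. Conditioning $\pi$ on $B_a$ changes the law of the sample by at most $n^{-A-1}$ in total variation. So \eqref{eq:main}, with $A+1$ in place of $A$, gives \eqref{eq:main2}.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:adapt}]
Work in regime (B) with $A=1$. We show that $\langle f,Sf\rangle\ge c\|f\|^2$ on a subspace of codimension at most $CK$. Lemma~\ref{lem:det} then gives $(\hat k-CK)\log(1+ct)\le CL$, so that $\hat k\le C'K$.

Fix $\delta\in(0,1)$. Define $\Pi$ by $\langle f,\Pi f\rangle=\frac1n\sum\bar f(X_i)^2$, where the sum is over the exceptional indices in Proposition~\ref{prop:stat}(iv). Then $0\preceq\Pi\preceq I$, and $\Pi$ has rank at most $C_\delta K$. We have $|\nabla\log\hat g(X_i)|\le CR$ for all $i$. By \eqref{eq:regB}, this improves to $C\delta R$ for the non-exceptional indices. Hence \eqref{eq:leib} gives
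\[
M_l^*M_l\preceq(C\delta R)^2(I+W),\qquad W=\delta^{-2}(S+\Pi),
\]
with $C$ independent of $\delta$. Moreover,
\[
\log\det(I+tW)\le\delta^{-2}\big(\log\det(I+tS)+t\tr\Pi\big)\le C_\delta L.
\]
So \eqref{eq:chain} holds with $\omega=C\delta R$ on a subspace $F_0$ of codimension at most $C_\delta K$.

Let $f\in F_0$ with $\|f\|=1$. The Hermite coefficients of $\partial^\beta f$ are $c_{\alpha+\beta}\sqrt{(\alpha+\beta)!/\alpha!}$. Arguing as in \eqref{eq:herm} and using \eqref{eq:reg}, we get on $B_{2C_0R}$, for $|\beta|\le d+2$,
\[
|\partial^\beta\bar f|\le\exp\big(C_\eta\delta^2R^2+C\eta R^2+C\tau R\big)\le n^{1/10}.
\]
The last step holds once we fix first $\eta$ and then $\delta$ small enough. Let $h=\zeta\bar f$, where $\zeta$ is a smooth cutoff with bounded derivatives that equals one near $B_{C_0R}$ and is supported in $B_{2C_0R}$.

Let $(e_m)_{m\in\Z^d}$ be the Fourier characters of the centered cube of side $5C_0R$. Every smooth $\phi$ supported in $B_{2C_0R}$ satisfies
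\[
|\G\phi|\le CR^{d+1}\|\phi\|_{C^{d+1}}\sum_m(1+|m|)^{-d-1}|\G e_m|.
\]
By Hoeffding's inequality, the sum has $L^r$ norm at most $C\sqrt{nr}$ for all $r\geq1$. So with high probability, $|\G\phi|\le n^{2/3}\|\phi\|_{C^{d+1}}$ for all such $\phi$. Taking $\phi=h^2$ and $\phi=|\nabla h|^2/\rho^2$ gives, uniformly in $f$,
\begin{equation}\label{eq:pop}
\int h^2p=1+o(1),\qquad J:=\int\frac{|\nabla h|^2}{\rho^2}\,p=\langle f,Sf\rangle+o(1).
\end{equation}

By \eqref{eq:regB}, $-p^{-1}\dv(px/\rho^2)\ge|x|^2/\rho^2-b/\tau-d/\tau^2$. Multiplying by $h^2p$ and integrating by parts, we obtain
\[
\frac12\int_{|x|\ge\tau}h^2p\le\int\frac{|x|^2}{\rho^2}h^2p\le3\sqrt J+o(1).
\]
Now split $[-\tau,\tau]^d$ into $2^dK$ cubes of side $1/\tau$, and require $h$ to have Lebesgue mean zero on each. These are $2^dK$ linear conditions on $f$. On each cube, $\rho\asymp\tau$ and $p$ varies by a bounded factor. So Poincar\'e's inequality gives $\int_{[-\tau,\tau]^d}h^2p\le CJ$. Altogether $1\le CJ+6\sqrt J+o(1)$, and \eqref{eq:pop} yields $\langle f,Sf\rangle\ge c$.
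\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:det}]
For a finite convex function $\Phi$ and a probability density $h$, the change of variables formula for convex gradients \cite[Section 4]{McC97} gives
\[
\int h(\nabla\Phi)\det\nabla^2\Phi\le1,
\]
where $\nabla^2\Phi$ is the Alexandrov Hessian. We take
\[
\Phi(x)=\sum_i(\psi-t\log g)(x_i)+t\Psi(x).
\]
This function is convex by \eqref{eq:reg}, because $t\to0$. Let $\tilde p$ be the density of $\nabla\psi(X_1)$, and take $h=\tilde p^{\otimes n}$. By Markov's inequality, with probability at least $1-e^{-AL}$,
\begin{equation}\label{eq:markov}
\det\nabla^2\Phi(X)\prod_i\frac{\tilde p(\nabla_i\Phi(X))}{p(X_i)}\le e^{AL}.
\end{equation}

With $\ell=\log(\hat p/p)$ held fixed, we have $\Phi(x)=\sum_i(\psi+t\ell)(x_i)+t\Psi_0(x)$. Let $\Sigma$ be block diagonal with blocks $\nabla^2(\psi+t\ell)(X_i)$. These blocks lie between $\frac12\rho(X_i)^2I$ and $4\rho(X_i)^2I$. By Lemma~\ref{lem:hess}, $\nabla_i\Phi(X)=\nabla(\psi+t\ell)(X_i)$ and
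\[
\det\nabla^2\Phi(X)\ge\det\Sigma\cdot\det(I+t\Gamma^\top\Sigma^{-1}\Gamma)\ge\det\Sigma\cdot\det(I+tS/4).
\]
So \eqref{eq:markov} implies
\begin{equation}\label{eq:det}
\log\det(I+tS/4)\le AL-\sum_i\log r_t(X_i),\qquad r_s=\frac{\tilde p(\nabla\psi+s\nabla\ell)\det(\nabla^2\psi+s\nabla^2\ell)}{p}.
\end{equation}

Let $T_s=(\nabla\psi)^{-1}\circ(\nabla\psi+s\nabla\ell)$. Then $r_s=p(T_s)\det(\nabla T_s)/p$, so $r_0=1$ and $\partial_s\log r_s|_{s=0}=\cA\ell$. For the second derivative, write
\[
\log\tilde p=(\log p-\log\det\nabla^2\psi)\circ(\nabla\psi)^{-1}.
\]
The first two derivatives of the outer function are $O(\rho)$ and $O(\rho^2)$. Those of the inner map are $O(\rho^{-2})$ and $O(\rho^{-5})$. Hence $\nabla^2\log\tilde p=O(\rho(x)^{-2})$ at the point $\nabla\psi(x)$. For $0\le s\le t$ we have $|T_sx-x|\le Ct\rho(x)/\tau^2$, so $\rho(T_sx)\asymp\rho(x)$. Therefore
\[
|\partial_s^2\log r_s|\le C(\rho^{-2}|\nabla\ell|^2+\rho^{-4}|\nabla^2\ell|^2).
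\]
By Proposition~\ref{prop:stat}(ii) and (iii), the right side of the inequality in \eqref{eq:det} is at most $AL+CtK+Ct^2K^{3/2}\le CL$. Finally, $\log\det(I+tS)\le4\log\det(I+tS/4)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
Put $N=\Lambda^D$. For $\lambda\ge0$ and an integer $j\ge1$,
\[
1+\lambda\le(1\vee N/j)(1+j\lambda/N)\le(1\vee N/j)(1+\Lambda\lambda/N)^{1+j/\Lambda}.
\]
Apply this to the $j$ largest eigenvalues of $W$. It follows that the geometric mean of the $j$ largest singular values of each $M_l$ is at most $2\omega(1\vee N/j)e^{\Lambda/j}$. The product of the $j$ largest singular values is submultiplicative. So the $j$th singular value of $M^\beta$ is at most the $|\beta|$th power of this bound. Taking $j=\lfloor y\rfloor+1$, we find for every real $y>0$ a subspace $V(\beta,y)$ of codimension at most $y$ on which
\begin{equation}\label{eq:step}
\|M^\beta f\|\le\big(2\omega(1\vee N/y)\,e^{\Lambda/(1\vee y)}\big)^{|\beta|}\|f\|.
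\end{equation}
If $j$ exceeds the dimension, we take the zero subspace.

We chain these bounds along binary expansions. If $2^h\le\|\alpha\|_\infty<2^{h+1}$, let
\[
\alpha^{(r)}=2^{h-r}\lfloor\alpha/2^{h-r}\rfloor,\qquad-1\le r\le h.
\]
Then $\alpha^{(-1)}=0$, $\alpha^{(h)}=\alpha$ and $\alpha^{(r)}-\alpha^{(r-1)}\in\{0,2^{h-r}\}^d$. Given $h$ and $r\ge0$, there are at most $2^{d(r+1)}$ pairs $(\alpha^{(r-1)},\alpha^{(r)})$. Define $\kappa_h$, the real number $r_h$, and $y_{h,r}$ by
\[
\kappa_h=(1+|h-\log_2\omega^2|)^{-3/2},\qquad2^{Dr_h}=N\kappa_h,\qquad y_{h,r}=N\kappa_h2^{-Dr}\big(2^{-r}+2^{-|r-r_h|/2}\big).
\]
For all $0\le r\le h$ and all such pairs, require
\[
M^{\alpha^{(r-1)}}f\in V(\alpha^{(r)}-\alpha^{(r-1)},y_{h,r}).
\]
These conditions define a subspace of codimension at most $\sum_{h,r}2^{d(r+1)}y_{h,r}\le CN$.

We have $N/y_{h,r}\le2^{(D+1)r}/\kappa_h$. Since $D\ge2$, we also have $y_{h,r}\ge2^{3(r_h-r)/2}$ for $r\le r_h$. Hence
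\[
\sum_r2^{-r}\log(1\vee N/y_{h,r})\le C\log\frac e{\kappa_h},\qquad\sum_r\frac{2^{-r}\Lambda}{1\vee y_{h,r}}\le C\Lambda2^{-r_h}=C\kappa_h^{-1/D}.
\]
Both sums are at most $C\kappa_h^{-1/2}$. Put $j=|\alpha|$ and $x=j/\omega^2$, so that $\kappa_h^{-1/2}\le C(1+|\log x|)^{3/4}$. Multiplying the bounds \eqref{eq:step} along the chain gives
\[
\frac{\|M^\alpha f\|}{\|f\|}\le\big(\omega e^{C(1+|\log x|)^{3/4}}\big)^j\le\big(C\omega e^{|\log x|/4}\big)^j=j^{j/2}\big(C(x^{-1/4}\vee x^{-3/4})\big)^{x\omega^2}.
\]
Finally, $j^j\le(ed)^j\alpha!$, and $x\log\big(C\eta^{-1}(x^{-1/4}\vee x^{-3/4})\big)$ is bounded above on $x>0$. This proves \eqref{eq:chain}.
\end{proof}

\section{Statistical estimates for the NPMLE}\label{sec:stat}

This section proves Proposition~\ref{prop:stat}. For $q=p_\gamma\in\cQ$, write
\[
u=q-p,\quad w=q+p,\quad v=\frac uw,\quad\ell=\log\frac qp,\quad\cH=K+n\int\frac{u^2}w,\quad\epsilon=\sqrt{\cH/n}.
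\]
Let $\cT$ consist of $v$, $\cA\ell$ and the functions $\rho^{-|\beta|}\partial^\beta\ell$ with $|\beta|\in\{1,2\}$. By \eqref{eq:reg}, all of them are bounded by $C$. We bound $\G h$ for $h\in\cT$, uniformly over $q\in\cQ$ with $\cH\le K^2$. We use two analytic lemmas, proved after the proposition.

\begin{lemma}\label{lem:struct}
Suppose that $\cH\le K^2$. Then $|\cF u(\xi)|\le\epsilon e^{C\tau^2-|\xi|^2/4}$. In regime (B), there is also a decomposition $u=p_\nu+u_0$ with $0\le\nu\le\gamma$ and $|\partial^\beta(u_0/\varphi)|\le C_\beta\epsilon e^{C\tau\rho}$.
\end{lemma}

The second lemma is a weighted Bernstein inequality. Chen and Wu \cite{CW26} use $L^2$ inequalities of this kind to compare regret with Hellinger distance. Lowering the exponent on the left lets us allow any log-Lipschitz weight without a logarithmic loss.

\begin{lemma}\label{lem:bern}
On a torus $(\R/\lambda\Z)^d$ with its uniform probability measure, let $P$ be a trigonometric polynomial with frequencies in $[-\sigma,\sigma]^d$. Let $V$ be real and $\sigma$-Lipschitz. Then
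\[
\|e^V\partial^\beta P\|_{4/3}\le C_\beta\,\sigma^{|\beta|}\|e^VP\|_2 ,
\]
where $C_\beta$ depends only on $\beta$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:stat}]
\emph{Step 1: a partition into $O(K)$ cells.}
In regime (G), let $C_1=3$. In regime (B), use Lemma~\ref{lem:struct} and \eqref{eq:regB} to choose an integer $C_1\ge 3$ such that
\begin{equation}\label{eq:u0}
|\partial^\beta(u_0/p)|\le n^{-1/3},\qquad|\partial^\beta(u_0/\sqrt p)|\le\epsilon e^{-|x|^2/8}
\end{equation}
for $C_1\tau/2\le|x|\le2R$ and $|\beta|\le d+3$. Each cell $E$ comes with a box $Q\supset E$. There are three kinds, and the last two occur only in regime (B).
\begin{itemize}
\item \emph{Inner cells} are the cubes $E=Q$ of side $1/\tau$ that tile $[-C_1\tau,C_1\tau]^d$.
\item \emph{Middle cells} are the unit lattice cubes $E=Q$ outside this region whose center $z$ satisfies $|z|\le\sqrt2R-C_2$, where $C_2=b+2\sqrt d+2$.
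\item \emph{Edge cells} come from the $O(R^{d-1})$ unit lattice cubes with $\big||z|-\sqrt2R\big|<C_2$. We cut each such cube into slices $E$ of thickness $1/R$ orthogonal to $z$. The box $Q$ has side $1/R$ along $z$ and side $\sqrt d$ in the other directions.
\end{itemize}
There are $O(K)$ cells, because $R^d\le K$. The concentric dilates $3Q$ have bounded overlap. The region outside all cells has probability at most $1/n$ under $p$. So it contains at most $K$ observations, except with probability $1/K!$.

Let $\|h\|_{Q,s}$ be the $C^s$ norm of $h$ on $2Q$, computed in coordinates in which $Q=[-1,1]^d$. Put
\[
\lambda_Q=n|Q|\min_{3Q}p,\qquad\cH_Q=n\int_{3Q}\frac{u^2}w,\qquad a_Q=\sqrt{n|Q|}\,\max_{h\in\cT}\|h\sqrt p\|_{Q,d+1}.
\]
Then $\sum_Q\cH_Q\le C\cH$. Middle cells have $\lambda_Q\ge e^R$. For inner and edge cells, \eqref{eq:reg} and \eqref{eq:regB} show that the derivatives of $\log p$ in box coordinates are bounded on $3Q$. In particular, $p$ varies by a bounded factor there.

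\smallskip
\emph{Step 2: the noise in each cell.}
Let $\chi_Q=\one_E\sqrt{\lambda_Q/(n|Q|p)}$. Then $0\le\chi_Q\le1$ and $n\int\chi_Q^2p\le\lambda_Q$. Let $(e_m)_{m\in\Z^d}$ be the Fourier characters of $2Q$. Define $Y_Q$ and $Z_Q\ge0$ by
\[
Y_Q=|\G\chi_Q^2|+\sum_m(1+|m|)^{-d-1}|\G(\chi_Qe_m)|=Z_Q\sqrt{\lambda_Q}+Z_Q^2 .
\]
These variables do not depend on $q$. We claim that with high probability
\begin{equation}\label{eq:noise}
\sum_QZ_Q^4\le CK,\qquad\text{and hence}\qquad\sum_QZ_Q^2\le CK.
\end{equation}

Each cell has probability $o(1)$, so we can divide the cells into two groups of probability at most $2/3$ each. The sample is a Poisson process of intensity $np$ conditioned to have $n$ points. For an event determined by one group, this conditioning increases the probability by at most the factor
\[
\sup_{\mu\ge n/3,\ j\ge0}\frac{\PP(\mathrm{Poi}(\mu)=j)}{\PP(\mathrm{Poi}(n)=n)}\le C.
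\]
It therefore suffices to treat the Poisson process, for which the $Z_Q$ are independent. Bernstein's inequality gives $\|Y_Q\|_{L^r}\le C(\sqrt{\lambda_Qr}+r)$ for $r\geq1$, so $\E e^{cZ_Q^2}\le2$. Thus all $Z_Q^2\le C'\sqrt K$, except with probability $e^{-A\sqrt K}$. For $\mu=c/(2C'\sqrt K)$,
\[
\E\exp\big(\mu Z_Q^4\one\{Z_Q^2\le C'\sqrt K\}\big)\le1+\mu\,\E\big[Z_Q^4e^{cZ_Q^2/2}\big]\le1+C\mu.
\]
Chernoff's bound now gives \eqref{eq:noise}, with failure probability at most $Ce^{-A\sqrt K}\le Ce^{-AL}$.

For $h\in\cT$, write $h\one_E=\chi_Q\cdot h\sqrt{n|Q|p/\lambda_Q}$. Multiply the second factor by a cutoff that equals one on $Q$ and is supported inside $2Q$, and expand it in the $e_m$. The coefficients are at most $C(1+|m|)^{-d-1}a_Q/\sqrt{\lambda_Q}$. Also,
\begin{equation}\label{eq:count}
\sum_i\chi_Q(X_i)^2\le\lambda_Q+Y_Q\le2(\lambda_Q+Z_Q^2).
\end{equation}
It follows that
\begin{equation}\label{eq:cell}
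|\G(h\one_E)|\le Ca_Q\Big(Z_Q+\frac{Z_Q^2}{\sqrt{\lambda_Q}}\Big),\qquad\sum_{X_i\in E}h(X_i)^2\le2a_Q^2\Big(1+\frac{Z_Q^2}{\lambda_Q}\Big).
\end{equation}
By \eqref{eq:count}, an inner or edge cell contains at most $C(\lambda_Q+Z_Q^2)$ observations.

\smallskip
\emph{Step 3: inner cells.}
Here $\rho\asymp\tau$, and \eqref{eq:reg} gives $\|v\|_{Q,d+3}\le C$ and $\|h\|_{Q,d+1}\le C$ for $h\in\cT$. We also have $\|h\|_{Q,d+1}\le C\|v\|_{Q,d+3}$. Indeed, this is trivial if $\|v\|_{Q,d+3}>1/2$, and otherwise it follows from $\ell=2\operatorname{artanh}v$. Thus $a_Q\le C\sqrt{\lambda_Q}$. Using $p\le w$, \eqref{eq:reg} for $w/2$, and the embedding $W^{d,1}\subset C^0$, we further get
\begin{equation}\label{eq:sob}
a_Q\le C\sqrt{n\tau^{-d}}\sum_{|\beta|\le2d+3}\tau^{-|\beta|}\avg_{2Q}\frac{|\partial^\beta u|}{\sqrt w}.
\end{equation}

Let $\Omega=[-2C_1\tau,2C_1\tau]^d$, and choose $C_3$ with $w\ge e^{-2C_3\tau^2}$ on $\Omega$. For a large constant $M$, let $\Omega'=[-M\tau,M\tau]^d$ and $\zeta=\one_{\Omega'/2}*\varphi$. Periodize $\zeta u$ with period $4M\tau$, and let $P$ be the part of its Fourier series with frequencies in $\Omega'$. Lemma~\ref{lem:struct} gives
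\[
|\partial^\beta u|\le C_\beta\epsilon e^{C\tau^2},\qquad|\cF(\zeta u)(\xi)|\le C(M\tau)^d\epsilon e^{C\tau^2-|\xi|^2/6}.
\]
The function $1-\zeta$ and its derivatives are $O(e^{-cM^2\tau^2})$ on $\Omega$. The function $\zeta$ and its derivatives are $O(e^{-c|x|^2})$ outside $\Omega'$. So for large $M$, with $\epsilon'=\epsilon e^{-(C_3+1)\tau^2}$,
\[
|\partial^\beta(P-u)|\le\epsilon'\ \text{ on }\Omega\quad(|\beta|\le2d+3),\qquad|P|\le|u|\one_{\Omega'}+\epsilon'\ \text{ on }2\Omega'.
\]

Set $V=\min(-\frac12\log w,\,C_3\tau^2)$ on $\Omega'$, and extend it to the torus by reflection in the faces. Then $V$ is $C\tau$-Lipschitz, $e^V=w^{-1/2}$ on $\Omega$, and $\|e^VP\|_2\le C\epsilon\tau^{-d/2}$. Lemma~\ref{lem:bern} yields
\[
\tau^{-|\beta|}\Big(\avg_\Omega\big|\partial^\beta u/\sqrt w\big|^{4/3}\Big)^{3/4}\le C\epsilon\tau^{-d/2}.
\]
Combining this with \eqref{eq:sob} and Jensen's inequality, we obtain
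\begin{equation}\label{eq:inner}
\Big(\sum_{\rm inner}a_Q^{4/3}\Big)^{3/4}\le C\sqrt{n\tau^{-d}}\,K^{3/4}\epsilon\tau^{-d/2}=CK^{1/4}\sqrt\cH .
\end{equation}

\smallskip
\emph{Step 4: middle and edge cells.}
Here we use the positivity of $\nu$. If $G(x)=\int e^{y\cdot x}\mu(dy)$ with $\mu\ge0$, then $\|G\|_{Q,s}\le C_s\avg_{3Q}G$ for every box $Q$. By affine invariance it suffices to check $Q=[-1,1]^d$, where this follows from
\[
|y^\beta|e^{2\|y\|_1}\le C_\beta\prod_l\frac{\sinh(3y_l)}{3y_l}.
\]
Let $z$ be the center of $Q$. Then $\sqrt{\varphi(x)}$ is proportional to $e^{-z\cdot x/2}e^{-|x-z|^2/4}$. So by \eqref{eq:regB}, each of $p_\nu/p$ and $p_\nu/\sqrt p$ has the form $Ge^\phi$, with $\phi$ and its derivatives bounded on $3Q$. Hence
\begin{equation}\label{eq:harnack}
\|h\|_{Q,d+3}\le C\avg_{3Q}h\qquad\text{for }h\in\{p_\nu/p,\ p_\nu/\sqrt p\}.
\end{equation}

From now on let $f=u/p$, so that $u^2/w=pf^2/(2+f)$. Fix $T\ge2$. Call a middle or edge cell \emph{heavy} if $\avg_{3Q}|f|>T$, and \emph{light} otherwise. For a heavy cell, the Cauchy--Schwarz inequality gives $\avg_{3Q}f^2/(2+f)\ge T/2$, so $\cH_Q\ge T\lambda_Q/2$. Since $\cH\le K^2<e^R$, every heavy cell is an edge cell, and
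\begin{equation}\label{eq:heavy}
\sum_{\rm heavy}\lambda_Q\le C\cH/T.
\end{equation}

For a light cell, \eqref{eq:u0} and \eqref{eq:harnack} give $\|f\|_{Q,d+3}\le CT$, and $f\ge-1/2$ on $2Q$. Each of $v$ and $\ell$ is $f$ times a smooth function of $f$. Moreover $\sqrt p\,\partial^\beta\ell=(\nabla-\frac12\nabla\log p)^\beta(\ell\sqrt p)$. In box coordinates, the coefficients of $\rho^{-1}\nabla$ and the function $\rho^{-1}\nabla\log p$ are bounded together with their derivatives. Therefore
\[
a_Q\le C_T\sqrt{n|Q|}\,\|f\sqrt p\|_{Q,d+3}\le C_T\sqrt{n|Q|}\Big(\avg_{3Q}(|f|\sqrt p)+\epsilon\sup_{3Q}e^{-|x|^2/8}\Big).
\]
By Cauchy--Schwarz, $n|Q|\big(\avg_{3Q}(|f|\sqrt p)\big)^2\le(2+T)\cH_Q$. Summing over the light cells,
\begin{equation}\label{eq:light}
\sum_{\rm light}a_Q^2\le C_T\cH.
\end{equation}
Light cells also satisfy $a_Q\le C_T\sqrt{\lambda_Q}$. For edge cells this follows from $\|f\|_{Q,d+3}\le CT$. For middle cells it follows from \eqref{eq:light} and $\cH\le\lambda_Q$.

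\smallskip
\emph{Step 5: conclusion.}
On inner and light cells, sum \eqref{eq:cell} using H\"older's inequality with \eqref{eq:noise}, \eqref{eq:inner} and \eqref{eq:light}. On heavy cells and outside all cells, use $|h|\le C$, the bounds on the number of observations, and \eqref{eq:heavy}. For all $q\in\cQ$ with $\cH\le K^2$ and all $h\in\cT$, we get
\begin{equation}\label{eq:unif}
|\G h|\le C_T\sqrt{K\cH}+C_4\cH/T,\qquad\sum_ih(X_i)^2\le C_T\sqrt K\,\cH,
\end{equation}
where $C_4\ge1$ does not depend on $T$. Fix $T=4C_4$.

Let $q=(1-s)p+s\hat p$ with $s\in[0,1]$. Integrating \eqref{eq:kkt} against $\pi$ and using convexity gives $\sum_i(p/q)(X_i)\le n$. Since $2v\ge1-p/q$, we have $\sum_iv(X_i)\ge0$. Also $\int vp=-\frac12\int u^2/w$. So whenever $\cH\le K^2$,
\[
\tfrac12(\cH-K)\le\G v\le C\sqrt{K\cH}+\tfrac14\cH,
\]
which forces $\cH\le CK$. As $\cH$ is continuous in $s$ and equals $K$ at $s=0$, this bound holds at $s=1$. This proves (i). Parts (ii) and (iii) follow from \eqref{eq:unif} and $\int(\cA\ell)p=0$.

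For (iv), the estimates above show that $\rho^{-2}|\nabla\ell|^2$ sums to at most $CK$ over the observations outside the inner cells. Now suppose that $|\nabla\ell|>\delta\rho$ somewhere in an inner cell. In box coordinates, $\ell$ has bounded gradient and Hessian. So $|\ell|\ge c_\delta$ on a fraction $c_\delta$ of $3Q$, which gives $\cH_Q\ge c'_\delta\lambda_Q$. Such cells therefore contain at most $C\sum(\lambda_Q+Z_Q^2)\le C_\delta K$ observations in total.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:struct}]
In regime (G), use $|\cF u(\xi)|\le2e^{-|\xi|^2/2}$ and $\epsilon\ge n^{-1/2}\ge e^{-\tau^2/2}$. In regime (B), we compare moments by Hermite interpolation, as in \cite{WY20}. Let $\Delta=\gamma-\pi$ and $m=2\tau^2$.

For $1\le j\le m$, we claim that
\[
\int\rho^{2j}w\le(C\tau)^{2j}+\epsilon^2(CR)^{2j}\le(C'\tau)^{2j}.
\]
On $B_{CR}$, the first inequality follows from $w\le4p+4u^2/w$. The rest of the integral is at most $(CR)^{2j}/n$ by Gaussian tails. The second inequality holds because $\epsilon^2=n^{-1+o(1)}$ and $(CR/\tau)^{2m}=n^{o(1)}$. The monic Hermite polynomials satisfy $|\mathrm{He}_j(y)|\le(|y|+\sqrt j)^j$. So for every unit vector $e$, Cauchy--Schwarz gives
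\begin{equation}\label{eq:mom}
\Big|\int(e\cdot\theta)^j\,d\Delta\Big|=\Big|\int\mathrm{He}_j(e\cdot x)u(x)\,dx\Big|\le\epsilon(C\tau)^j,\qquad j\le m.
\end{equation}

Choose nodes $y_1,\dots,y_m\in[-b,b]$ in equal pairs, as follows. For the first choice of $\tau$ in (B), take them all to be zero. For the second, include the projections on $e$ of all atoms of $\pi$. Let $P_j(\theta)=\prod_{i\le j}(e\cdot\theta-y_i)$. Then $P_m\ge0$ and $\int P_m\,d\pi\le\epsilon\tau^m$. Indeed, in the first case $(b/\tau)^m\le n^{-1/2}$, and in the second the integral vanishes. By \eqref{eq:mom}, $|\int P_j\,d\Delta|\le\epsilon(C\tau)^j$ for $j\le m$, and so $\int P_m\,d(\gamma+\pi)\le\epsilon(C\tau)^m$.

Let $\xi=|\xi|e$. The divided differences of order $j$ of $y\mapsto\exp(i|\xi|y)$ are at most $|\xi|^j/j!$ in modulus. Newton's interpolation formula with remainder therefore gives
\begin{equation}\label{eq:cf}
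|\cF\Delta(\xi)|\le\epsilon\sum_{j\le m}\frac{(C\tau|\xi|)^j}{j!}\le\epsilon\min\big\{e^{C\tau|\xi|},\ e^{C\tau^2}(1\vee|\xi|/\tau)^m\big\}.
\end{equation}
The first term in the minimum gives the bound on $\cF u=e^{-|\xi|^2/2}\cF\Delta$.

For the decomposition we use an Ehrenpreis cutoff. Let $N=m+d+1$, and let $\zeta$ be $\one_{[-2\tau,2\tau]^d}$ convolved $N$ times with the uniform density on $[-\tau/N,\tau/N]^d$. Then $0\le\zeta\le1$, $\zeta=1$ on $B_b$, and $\zeta$ is supported in $[-3\tau,3\tau]^d$. Also $|\partial^\beta\zeta|\le(N/\tau)^{|\beta|}$ for $|\beta|\le N$. Put $\nu=(1-\zeta)\gamma$. Then
\[
\frac{u_0}\varphi(z)=\int\phi_z\,d\Delta,\qquad\phi_z(\theta)=\zeta(\theta)e^{\theta\cdot z-|\theta|^2/2},
\]
and this function is entire in $z\in\mathbb C^d$. Cauchy's estimates for the exponential factor, on polydiscs of radius $\tau$, give $|\partial^\beta\phi_z|\le(C\tau)^{|\beta|}e^{C\tau^2+C\tau|z|}$ for $|\beta|\le N$. Hence
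\[
|\cF\phi_z(\xi)|\le e^{C\tau^2+C\tau|z|}(1\vee|\xi|/\tau)^{-N}.
\]
By Fourier inversion and \eqref{eq:cf}, $|(u_0/\varphi)(z)|\le\epsilon e^{C\tau^2+C\tau|z|}$. Cauchy's estimates in $z$ finish the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bern}]
It suffices to prove $\|e^V\partial_lP\|_r\le C_{r,r'}\sigma\|e^VP\|_{r'}$ for $1\le r<r'<\infty$, and then to iterate through intermediate exponents. By Fubini's theorem and Jensen's inequality, we may take $d=1$.

Let $\cP_y$ be the Poisson semigroup, $1/s=1/r-1/r'$, and $0<y\le y_0:=1/(s\sigma)$. The function $e^{\pm i\sigma z}P(z)$ is bounded and analytic in the half-plane $\pm\operatorname{Im}z>0$. Hence $\log|P(\cdot\pm iy)|\le\sigma y+\cP_y\log|P|$, and Jensen's inequality gives
\[
e^V|P(\cdot\pm iy)|\le e^{\sigma y}\,e^{V-\cP_yV}\,\cP_y(e^V|P|).
\]
Comparing Fourier multipliers, $V-\cP_yV$ is the conjugate function of $\int_0^y\cP_{y'}V'\,dy'$, and this integral is bounded by $\sigma y\le1/s$. Zygmund's inequality \cite[Chapter VII, Section 2]{Zyg59} states that if $h$ is real and $|h|\le1$, then its conjugate satisfies $\avg e^{|\tilde h|}\le C$. So $\|e^{V-\cP_yV}\|_s\le C$. By H\"older's inequality,
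\[
\|e^VP(\cdot\pm iy)\|_r\le C\|e^VP\|_{r'}.
\]
Now apply Cauchy's formula on circles of radius $y_0$. Since $V$ changes by at most one over that distance, we get $\|e^VP'\|_r\le Cy_0^{-1}\|e^VP\|_{r'}$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We keep the notation of Section~\ref{sec:stat}, with $q=\hat p$.

\subsection{Mixing distributions with a density}

Here an estimator with few atoms cannot be accurate enough. This reasoning is standard \cite{PW20,MWY25,HSW26}, and we include a short proof.

\begin{proof}[Proof of tightness in Theorems~\ref{thm:main} and~\ref{thm:adapt}(a)]
In the Gaussian case, first condition $\pi$ on a ball of radius $C\sqrt{\log n}$ as before. In both cases $R\asymp\sqrt{\log n}$, and Proposition~\ref{prop:stat}(i) gives $\epsilon\le n^{-1/3}$ with probability tending to one. Since $\pi$ and $\hat\pi$ are supported in $B_{C_0R}$, Cauchy--Schwarz gives
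\[
\Big|\int\theta^\alpha\,d(\hat\pi-\pi)\Big|=\Big|\int\mathrm{He}_\alpha\,u\Big|\le\epsilon(CR)^{|\alpha|},\qquad|\alpha|\le2R^2.
\]
After a translation, suppose that $\pi$ has density at least $\kappa$ on $[-r,r]^d$, where $r\le R$. Let $1\le N\le R^2$ and suppose that $\hat k<\binom{N+d}d$. Then some polynomial $P(\theta)=\sum_{|\alpha|\le N}c_\alpha(\theta/r)^\alpha$ with $\sum|c_\alpha|=1$ vanishes on $\supp(\hat\pi)$. Expanding in Legendre polynomials shows that $\int_{[-r,r]^d}P^2\ge r^dC^{-N}$. Hence
\[
\kappa r^dC^{-N}\le\int P^2\,d(\pi-\hat\pi)\le n^{-1/3}(CR/r)^{2N}.
\]
For fixed $\kappa$ and $r$, this fails at $N=\lfloor c\log n/\log\log n\rfloor$. In the Gaussian case, we may take $r=c\sqrt{\log n}$ and $\kappa=n^{-1/6}$, and it fails at $N=\lfloor c'\log n\rfloor$. In each case $\hat k\ge\binom{N+d}d\geq N^d/d!$.
\end{proof}

\subsection{Finite mixtures}

Now the truth has few atoms, and the extra ones are caused by noise. As Hartigan \cite{Har85} observed, distant locations give nearly independent scores. We show that the NPMLE must respond to a constant fraction of them.

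\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:adapt}(b)]
Here $K\asymp R^d$. Let $\kappa_\theta$ be $\varphi(\cdot-\theta)/\sqrt p$, normalized in $L^2(dx)$. It is proportional to $e^{-|x-2\theta|^2/4}/\sqrt{g(x)}$, so \eqref{eq:regB} gives
\begin{equation}\label{eq:bump}
ce^{-(|y|+b)^2/4}\le\kappa_\theta(2\theta+y)\le Ce^{-(|y|-b)^2/4}.
\end{equation}
Put $s_\theta=\kappa_\theta/\sqrt{np}$ and $\Theta=\{\theta\in\Z^d:R/10\le|\theta|\le R/5\}$. Uniformly over $\Theta$, \eqref{eq:bump} gives
\[
\operatorname{Cov}(\G s_\theta,\G s_{\theta'})=\int\kappa_\theta\kappa_{\theta'}+o(1),\qquad n\int s_\theta^3\,p\le Cn^{-1/2}e^{2|\theta|^2}=o(1).
\]
By Lyapunov's central limit theorem, $(\G s_\theta,\G s_{\theta'})$ converges to a pair of independent standard normals, uniformly over $|\theta-\theta'|\ge\sqrt R$. By Chebyshev's inequality, with probability tending to one, $\G s_\theta>1$ for at least a tenth of the points of $\Theta$.

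Since $s_\theta$ is proportional to $\varphi(\cdot-\theta)/p$, condition \eqref{eq:kkt} gives
\[
\G s_\theta\le\sum_is_\theta(X_i)\Big(1-\frac{p(X_i)}{\hat p(X_i)}\Big)\le2\sum_is_\theta(X_i)|v(X_i)|.
\]
Let $\kappa=\sum_{\theta\in\Theta}\kappa_\theta$, which is bounded by $C$. Summing the positive parts over $\Theta$, we obtain
\begin{equation}\label{eq:respond}
cR^d\le\sum_i\frac{\kappa(X_i)|v(X_i)|}{\sqrt{np(X_i)}}.
\end{equation}

Let $U_0=\{R/10\le|x|\le R/2\}$ and $U_1=\{R/20\le|x|\le R\}$. Both are covered by middle cells. Let $U$ be the union of the cells with $3Q\subset U_0$. The sum $\sum_{X_i\notin U}\kappa(X_i)^2/(np(X_i))$ has mean $\int_{U^c}\kappa^2\le n^{-c}$, and $\sum_iv(X_i)^2\le CK^{3/2}$ by \eqref{eq:unif}. So the observations outside $U$ contribute $o_P(1)$ to \eqref{eq:respond}.

For a cell $Q\subset U$, \eqref{eq:noise} and \eqref{eq:count} give $\sum_{X_i\in Q}1/(np(X_i))\le C$. Since $|v|\le|u|/p$, this cell contributes at most $C\sqrt n\sup_Q|u|/\sqrt p$. Put $G=\sqrt n\,p_\nu/\sqrt p$. By \eqref{eq:u0} and \eqref{eq:harnack}, \eqref{eq:respond} implies the first inequality in
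\begin{equation}\label{eq:L1L2}
\int_{U_0}G\ge cR^d,\qquad\int_{U_1}G^2\le C\cH\le CR^d.
\end{equation}
The second follows from \eqref{eq:u0} and the bound $w\le Cp$ on middle cells, which are all light.

Next, $\|\kappa_\theta\|_{L^1(U_0)}\le C\|\kappa_\theta\|_{L^2(U_1)}$ for every $\theta\in\R^d$. To see this, let $r$ be the distance from $2\theta$ to $U_0$. By \eqref{eq:bump}, the $L^1$ norm is at most $Ce^{-(r-b-1)_+^2/4}$. The $L^2$ norm is at least $ce^{-(r-b-1)_+^2/4}$, because $U_1$ contains a unit ball whose center is within $(r-2b-2)_+$ of $2\theta$.

Since $0\le\nu\le\hat\pi$, we can write $G=\sum_{j\le\hat k}c_j\kappa_{\theta_j}$ with $c_j\ge0$. All terms are nonnegative, so
\[
\int_{U_0}G\le C\sum_jc_j\|\kappa_{\theta_j}\|_{L^2(U_1)}\le C\Big(\hat k\sum_jc_j^2\|\kappa_{\theta_j}\|_{L^2(U_1)}^2\Big)^{1/2}\le C\Big(\hat k\int_{U_1}G^2\Big)^{1/2}.
\]
Together with \eqref{eq:L1L2}, this gives $\hat k\ge cR^d=c(\log n)^{d/2}$.
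\end{proof}

\section{Discussions}\label{sec:discuss}

\subsection{Statistical degree}

Polyanskiy and Wu \cite[Section 5.1]{PW20} propose comparing $\hat k$ with the number of components needed to approximate the model to statistical accuracy. For the subgaussian and compactly supported classes, the argument of Section~\ref{sec:lower} shows that accuracy alone forces the order of $\hat k$ in the worst case. Theorem~\ref{thm:adapt}(b) exhibits a second source of atoms. Even when one component suffices, the number of atoms is of the order of the volume of a ball of radius $\sqrt{\log n}$, the region that the data occupy. This is consistent with the $O_P(1)$ bound of \cite{HSW26}, where the available volume is fixed.

\subsection{Further open problems}

\paragraph{Finer asymptotics.}
Our results give orders of magnitude for fixed $d$, and we have not tracked how the constants depend on $d$. For a fixed finite mixture, does $\hat k/(\log n)^{d/2}$ converge in probability?

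\paragraph{Heavy tails.}
After truncation, \eqref{eq:main} applies to any mixing distribution. We have shown that it is sharp for $a\asymp\sqrt{\log n}$, but we do not expect this for much larger $a$. The correct dependence on $a$ in that range remains open.

\paragraph{Other exponential families.}
The space $F$ is closed under differentiation for any exponential family, and Lemma~\ref{lem:chain} does not involve the kernel. The estimates of Section~\ref{sec:stat} are specific to the Gaussian case. It would be interesting to know whether the method can reach the conjecture on mixtures of exponential distributions in \cite[Section 5.2]{PW20}.

\begin{thebibliography}{MWY25}

\bibitem[CW26]{CW26}
Jiafeng Chen and Yihong Wu.
Sharp regret--Hellinger bounds for Gaussian empirical Bayes via polynomial approximation.
arXiv:2605.02070, 2026.

\bibitem[Har85]{Har85}
J.~A. Hartigan.
A failure of likelihood asymptotics for normal mixtures.
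In \emph{Proceedings of the Berkeley Conference in Honor of Jerzy Neyman and Jack Kiefer}, volume~II, pages 807--810, 1985.

\bibitem[HM26]{HM26}
Shayan Hundrieser and Tudor Manole.
Minimax optimality of the NPMLE for Gaussian mixtures in Hellinger distance.
arXiv:2610.30109, 2026.

\bibitem[HSW26]{HSW26}
Yanjun Han, Yandi Shen, and Yihong Wu.
Self-regularization and structural adaptation of NPMLE for Gaussian mixture models in all dimensions.
arXiv:2610.40566, 2026.

\bibitem[Jia26]{Jia26}
Hansheng Jiang.
Polylogarithmic sparsity of randomly reweighted NPMLEs for Gaussian mixtures.
arXiv:2610.01088, 2026.

\bibitem[KW56]{KW56}
Jack Kiefer and Jacob Wolfowitz.
Consistency of the maximum likelihood estimator in the presence of infinitely many incidental parameters.
\emph{The Annals of Mathematical Statistics}, 27(4):887--906, 1956.

\bibitem[Lin83]{Lin83}
Bruce~G. Lindsay.
The geometry of mixture likelihoods: a general theory.
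\emph{The Annals of Statistics}, 11(1):86--94, 1983.

\bibitem[McC97]{McC97}
Robert~J. McCann.
A convexity principle for interacting gases.
\emph{Advances in Mathematics}, 128(1):153--179, 1997.

\bibitem[MW00]{MW00}
Mary Meyer and Michael Woodroofe.
On the degrees of freedom in shape-restricted regression.
\emph{The Annals of Statistics}, 28(4):1083--1104, 2000.

\bibitem[MWY25]{MWY25}
Yun Ma, Yihong Wu, and Pengkun Yang.
On the best approximation by finite Gaussian mixtures.
\emph{IEEE Transactions on Information Theory}, 2025.

\bibitem[PS25]{PS25}
Yury Polyanskiy and Mark Sellke.
Nonparametric MLE for Gaussian location mixtures: certified computation and generic behavior.
arXiv:2503.20193, 2025.

\bibitem[PW20]{PW20}
Yury Polyanskiy and Yihong Wu.
Self-regularizing property of nonparametric maximum likelihood estimator in mixture models.
arXiv:2008.08244, 2020.

\bibitem[SGS25]{SGS25}
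Jake~A. Soloff, Adityanand Guntuboyina, and Bodhisattva Sen.
Multivariate, heteroscedastic empirical Bayes via nonparametric maximum likelihood.
\emph{Journal of the Royal Statistical Society, Series B}, 87(1):1--32, 2025.

\bibitem[Wan26]{Wan26}
Haiyang Wang.
Almost-sure uniqueness of the Gaussian location NPMLE.
arXiv:2609.23903, 2026.

\bibitem[WL26]{WL26}
Xingzhou Wang and Zheng Li.
Sharp Hellinger risk of the multivariate Gaussian NPMLE.
arXiv:2611.31728, 2026.

\bibitem[WY20]{WY20}
Yihong Wu and Pengkun Yang.
Optimal estimation of Gaussian mixtures via denoised method of moments.
\emph{The Annals of Statistics}, 48(4):1981--2007, 2020.

\bibitem[Zyg59]{Zyg59}
Antoni Zygmund.
\emph{Trigonometric Series}, volume~I.
Cambridge University Press, second edition, 1959.

\end{thebibliography}

\end{document}
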